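# Sharp dimension-free identifiability of Gaussian mixtures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that if two mixtures of $k$ arbitrary Gaussians are at total variation distance $\eta$, then their components can be coupled with average total variation error $O(\eta^{1/(4k-2)})$. The constant depends only on $k$, and the exponent is optimal for every $k\geq 2$. This determines the best possible accuracy of outlier-robust parameter recovery. The dimension is eliminated by a family of derivations which are bounded in the Fock norm.

## 1. Introduction

Quantitative identifiability underlies the theory of learning Gaussian mixtures [KMV10, MV10, BS10, HP15]. In this paper we study its strongest form, in which both the mixtures and their components are compared in total variation and no constant may depend on the dimension. Inequalities of this form arose in robust statistics. Following work of Kane on two components [Kan21], Liu and Moitra [LM21] and Bakshi, Diakonikolas, Jia, Kane, Kothari and Vempala [BDJ+22] showed that an error $\eta$ in a mixture causes an error at most $O(\eta^{c(k)})$ in its components, for some $c(k)>0$. Their arguments do not identify the best exponent. We determine it for every $k$.

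Let $\mathcal G_{k,d}$ be the set of probability measures with at most $k$ atoms on the space of nondegenerate Gaussians on $\mathbb R^d$. For $G\in\mathcal G_{k,d}$, let $P_G=\int\gamma\,dG(\gamma)$ be the associated mixture. Let $W_p$ be the Wasserstein distance on $\mathcal G_{k,d}$ with ground metric $d_{TV}$.

**Theorem 1.1.** *There is a constant $C_k$ such that, for all $d$ and all $G,G'\in\mathcal G_{k,d}$,*
$$W_{4k-2}(G,G')^{4k-2}\leq C_k\,d_{TV}(P_G,P_{G'}).$$
*For $k\geq2$ the power $4k-2$ cannot be lowered, even for $W_1$ and $d=1$.*

**Remark 1.2.** Nothing is assumed about the weights, the means, the condition numbers or the separation of the components.

The sharp exponent was previously known in more restricted settings. For a known common covariance it is $2k-1$, by work of Heinrich and Kahn [HK18], Wu and Yang [WY20], and Doss, Wu, Yang and Zhou [DWYZ23]. Bui treats an unknown common covariance [Bui26]. Hardt and Price found the exponent $6$ for two components with different variances [HP15]. The closest result to ours is [MWR26], which obtains optimal rates for component-specific covariances on a compact parameter set. Its constants depend on the dimension, and that dependence is left open there.

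Theorem 1.1 has a statistical counterpart. Suppose that $N$ independent samples are drawn from $P_G$, and that an adversary inspects them and replaces at most $\eta N$ of them. Let $\mathcal R$ be the minimax value of $\mathbb E\,W_1(\widehat G,G)$ over $\mathcal G_{k,d}$.

**Theorem 1.3.** *For $k\geq2$, all $d,N\geq1$ and $0\leq\eta\leq1/2$,*
$$c_k\Big(\eta+\frac1{\sqrt N}\Big)^{1/(4k-2)}\leq\mathcal R\leq C_k\Big(\eta+\frac d{\sqrt N}\Big)^{1/(4k-2)}.$$
*In particular, $\mathcal R$ has exact order $\eta^{1/(4k-2)}$ once $N\geq d^2/\eta^2$.*

Without outliers, $O_k(d^2\varepsilon^{-(8k-4)})$ samples therefore suffice for accuracy $\varepsilon$. Neither exponent can be improved, since a single Gaussian already requires order $d^2$ samples [DMR20]. For $k=2$ our bound is $d^2\varepsilon^{-12}$, while the total variation bound of [HP15] is $d^{30}\varepsilon^{-36}$ up to logarithms. Their estimator runs in polynomial time and ours is not claimed to.

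The obstacle to a dimension-free bound is that total variation sees the Frobenius norm of a covariance difference, while projection onto a line sees only its operator norm. We show that the projected variances can be translated by amounts comparable to the missing Frobenius norm, at a bounded cost in the moments. The resulting univariate mixture need not be a projection of the original one, but its parameters are real, so the classical count of sign changes still applies.

### 1.1. Acknowledgements

Several ideas are borrowed. The proof of Lemma 3.1 follows the Bautin ideal method of Françoise and Yomdin [FY97]. The count of zeros is from [KMV10], and induction over scales of clusters is from [HK18]. Hermite generating functions and the reduction to overlapping components are used in [Kan21, LM21, BDJ+22]. Section 4 is a quantitative form of the principle that forms of high rank behave like independent variables [AH20, ESS19]. We claim no priority for the univariate statements of Sections 3 and 6.1, which are proved for completeness.

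### 1.2. Outline

Section 2 collects facts about Gaussian measures and polynomials, and Section 3 treats sums in one variable. In Section 4 we construct the derivations and prove the inequality for components close to a fixed Gaussian. Section 5 removes this restriction and proves the upper bounds. Section 6 proves the lower bounds, and Section 7 lists what remains open.

## 2. Analytic Background

### 2.1. Conventions

Fix a positive integer $n$ and put $r=2n-2$. In the applications, $n=2k$. The notation $\lesssim$ and the constants $c,C>0$ depend only on $n$ and on any parameters explicitly named. They never depend on $d$.

A *signed mixture* is a sum $P=\sum_{i=1}^nc_i\gamma_i$ of Gaussians with real coefficients. Shorter sums are padded by repeating a term with coefficient zero. For a set of indices $S$, put $P^S=\sum_{i\in S}c_i\gamma_i$ and $c(S)=\sum_{i\in S}c_i$. Given points indexed by $1,\dots,n$ in a metric space, we call $S$ *$\varepsilon$-isolated* if the points indexed by $S$ are at distance at least $\varepsilon$ from all the others.

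Let $\gamma^\circ$ be the centered translate of $\gamma$. We use the affine invariant metric
$$\rho(\gamma,\gamma')=d_{TV}(\gamma,\gamma')+d_{TV}(\gamma^\circ,\gamma'^\circ)^{1/2}\leq2 .$$
The standard Gaussian is denoted by $\gamma_0$.

### 2.2. Gaussian measures

**Lemma 2.1.** *Let $\gamma=\mathcal N(\mu,\Sigma)$, $\gamma'=\mathcal N(\mu',\Sigma')$ and $D=|\mu-\mu'|+\|\Sigma-\Sigma'\|_F$.*

*(a) If the eigenvalues of $\Sigma$ and $\Sigma'$ lie in $[1/M,M]$, then, with constants depending on $M$,*
$$1-e^{-cD^2}\leq d_{TV}(\gamma,\gamma')\leq(1-e^{-CD^2})^{1/2}\lesssim D.$$

*(b) If $d_{TV}(\gamma_0,\gamma)\leq\tau<1$, then the eigenvalues of $\Sigma$ lie in $[1/M,M]$ for some $M=M(\tau)$.*

*Proof.* The Hellinger affinity of $\gamma$ and $\gamma'$ is $e^{-B}$, where
$$B=\tfrac14(\mu-\mu')^T(\Sigma+\Sigma')^{-1}(\mu-\mu')+\tfrac12\sum_\lambda\log\frac{1+\lambda}{2\sqrt\lambda}$$
and $\lambda$ runs over the eigenvalues of $\Sigma^{-1/2}\Sigma'\Sigma^{-1/2}$. Le Cam's inequalities give $1-e^{-B}\leq d_{TV}\leq(1-e^{-2B})^{1/2}$. Under the hypothesis of (a), $B$ is comparable to $D^2$. Under that of (b), $B$ is bounded, and so is each of its nonnegative terms. ∎

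We also use hypercontractivity and the Carbery–Wright inequality [CW01] in the following form. The complex case follows by taking real and imaginary parts.

**Lemma 2.2.** *Let $p$ be a real or complex polynomial of degree at most $m$ in a Gaussian vector. Then $\|p\|_{L^q}\leq C_m\,q^{m/2}\|p\|_{L^2}$ for $q\geq2$. If $E$ has probability at least $\kappa>0$, then $\|p\|_{L^4}\leq C_{m,\kappa}\sup_E|p|$.*

### 2.3. The Fock norm

Let $z$ be a standard complex Gaussian vector in $\mathbb C^d$. The *Fock norm* of a holomorphic function is defined by $\|f\|^2=\mathbb E|f(z)|^2$. Monomials are orthogonal and $\|z^\alpha\|^2=\alpha!$. Hence a homogeneous polynomial $f$ of degree $j$ satisfies
$$\mathbb E\|\nabla^2f(z)\|_F^2=j(j-1)\|f\|^2,\qquad |f(\xi)|\leq\|f\|\ \text{ for }|\xi|\leq1. \tag{1}$$

For $P=\sum c_i\,\mathcal N(\mu_i,I+\Delta_i)$, define
$$F(z)=\int e^{z\cdot x-z\cdot z/2}\,dP(x)=\sum_ic_i\exp\big(\mu_i\cdot z+\tfrac12z^T\Delta_iz\big).$$
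Its homogeneous part of degree $j$ is $F_j=\sum_{|\alpha|=j}(\int H_\alpha\,dP)\,z^\alpha/\alpha!$, where the $H_\alpha$ are the Hermite polynomials. With $R=R(n)$ as in Lemma 3.1 below, put
$$[P]^2=\sum_{j\leq R}\|F_j\|^2,\qquad \psi_P=\sum_{|\alpha|\leq R}\Big(\int H_\alpha\,dP\Big)\frac{H_\alpha}{\alpha!}.$$
Orthogonality of the Hermite polynomials gives
$$\int\psi_P^2\,d\gamma_0=\int\psi_P\,dP=[P]^2. \tag{2}$$
If all $\|\Delta_i\|_{op}<1$, then $dP/d\gamma_0$ lies in $L^2(\gamma_0)$ and has norm $\|F\|$.

Any Gaussian can serve as the *base* in place of $\gamma_0$, after an affine change of coordinates.

## 3. Gaussian Sums in One Variable

A *Gaussian sum* is a function
$$f(t)=\sum_{i=1}^nc_i\exp(a_it+b_it^2/2)=\sum_jf_jt^j$$
with complex $c_i$ and complex parameters $\theta_i=(a_i,b_i)$. It is *real* if all these numbers are real. Put $|(a,b)|=\max(|a|,|b|^{1/2})$, which defines a metric on parameters. Replacing $f(t)$ by $f(st)$ multiplies this metric by $|s|$. We write $[f]_m=\max_{j\leq m}|f_j|$, and $f^S$ for the sum over $i\in S$.

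### 3.1. Finite determination

**Lemma 3.1.** *There is $R\geq r$, depending only on $n$, with the following properties. Suppose that all $|\theta_i|\leq s$.*

*(a) If $s\leq1$ and $j>R$, then $|f_j|\lesssim s^{j-R}[f]_R$.*

*(b) If $s\geq1$, then $|f(t)|\leq C\exp(Cs^2|t|^2)[f]_R$ for all $t\in\mathbb C$.*

*Proof.* Regard the $f_j$ as polynomials in the $3n$ variables $c_i,a_i,b_i$. The ideal they generate is generated by $f_0,\dots,f_R$ for some $R\geq r$. Fix a monic Gröbner basis of it.

For $\omega\in[1,\infty)^{3n}$, put $\|\sum p_\alpha x^\alpha\|_\omega=\sum|p_\alpha|\omega^\alpha$. On a finite set of monomials, a term order agrees with a positive weight. We can therefore choose $\omega$ so that the non-leading part of each basis element has at most half the norm of its leading monomial. A division step which removes a term of norm $\kappa$ then lowers the total norm by at least $\kappa/2$. Thus the quotients in the division of $f_j$ have total norm at most $2\|f_j\|_\omega$.

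Each basis element is a fixed combination of $f_0,\dots,f_R$, so $|f_j|\lesssim\|f_j\|_\omega[f]_R$ on the unit polydisc. The series $\sum_j2^j\|f_j\|_\omega$ converges, being the value of $f(2)$ at the point $\omega$. By linearity in the $c_i$,
$$\sum_j2^j|f_j|\leq C_0[f]_R\qquad\text{whenever all }|\theta_i|\leq1. \tag{3}$$
Applying (3) to $f(t/s)$ proves (a).

The same substitution reduces (b) to $s=1$. Let $T\geq1$ and $|t_0|\leq T$. The function $f(t_0+t/2T)$ is a Gaussian sum with parameters of size at most $1$. By (3) and Cauchy's estimates, the maximum of $|f|$ on the disc of radius $1/T$ about $t_0$ is at most $C_0$ times its maximum on the disc of radius $1/2T$. A chain of $\lceil2T^2\rceil$ such steps leads from $0$ to any point of modulus $T$. This proves (b). ∎

**Lemma 3.2.** *If all $|\theta_i|\leq M$ and $S$ is $\delta$-isolated, then $[f^S]_R\leq C_{M,\delta}[f]_R$.*

*Proof.* Otherwise there is a sequence with $[f^S]_R=1$ and $[f]_R\to0$. We may assume that $S$ is fixed and that each $\theta_i$ converges. Group the indices by their limit $(\alpha_J,\beta_J)$. Each group $J$ lies in $S$ or in its complement. Write
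$$f^J(t)=\exp(\alpha_Jt+\beta_Jt^2/2)\,g_J(t),\qquad m=\max_J[g_J]_R.$$
Then $m$ is bounded below, and the parameters of each $g_J$ tend to zero.

By Lemma 3.1(a), along a subsequence the functions $g_J/m$ converge locally uniformly to polynomials $p_J$, not all zero. By Lemma 3.1(b), $f/m\to0$. Hence $\sum_Jp_J\exp(\alpha_Jt+\beta_Jt^2/2)=0$. This is impossible, because these exponentials are linearly independent over $\mathbb C(t)$. ∎

### 3.2. Real sums

Kalai, Moitra and Valiant proved that a nontrivial real linear combination of $n$ univariate Gaussian densities with distinct variances has at most $2n-2$ zeros [KMV10]. This is the source of our exponent.

**Lemma 3.3.** *If $f$ is real and all $|\theta_i|\leq1$, then $[f]_R\lesssim[f]_r$.*

*Proof.* Otherwise there is a sequence with $[f]_R=1$ and $[f]_r\to0$. By Lemma 3.1(b), $|f(t)|\leq Ce^{C|t|^2}$. A subsequence therefore converges locally uniformly to a nonzero entire function which is $O(t^{r+1})$ at the origin.

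Fix $v>2C+1$ and let $u$ be the density of $\sum c_i\,\mathcal N(a_i,b_i+v)$. Its Fourier transform is $e^{-vt^2/2}f(it)$. These transforms converge with uniform Gaussian decay on the strip $|\operatorname{Im}t|\leq1$. Thus $u$ converges in the Schwartz space to a nonzero real function $u_\infty$, which is orthogonal to all polynomials of degree at most $r$.

If $u_\infty$ had at most $r$ sign changes, a nonzero polynomial of degree at most $r$ with the same signs would contradict orthogonality. So $u_\infty$ takes strictly alternating signs at $r+2$ points. The same holds for $u$ late in the sequence, even after its variances are perturbed to be distinct. This gives $2n-1$ zeros, a contradiction. ∎

**Proposition 3.4.** *Let $f$ be real with all $|\theta_i|\leq1$. If $S$ is $\varepsilon$-isolated and $\varepsilon\leq1$, then $\varepsilon^r|c(S)|\lesssim[f]_R$.*

*Proof.* We induct on the number of terms, keeping $r$ and $R$ fixed. If $S$ is empty or contains every index, then $|c(S)|\leq|f_0|$. Otherwise the parameters have diameter $\delta\in[\varepsilon,2]$. Put
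$$g(t)=\exp\big(-a_1t/\delta-b_1t^2/2\delta^2\big)\,f(t/\delta).$$
The parameters of $g$ have size at most $1$ and diameter $1$. By Lemma 3.3,
$$[g]_R\lesssim[g]_r\lesssim\delta^{-r}[f]_R.$$
The indices split into two nonempty sets which are $1/n$-isolated for $g$. For each such set $J$, induction and Lemma 3.2 give
$$(\varepsilon/\delta)^r|c(S\cap J)|\lesssim[g^J]_R\lesssim[g]_R.$$
Adding the two inequalities proves the claim. ∎

## 4. Derivations on the Algebra of Moments

Fix vectors $\mu_i\in\mathbb R^d$ and real symmetric matrices $\Delta_i$. Grade $\mathbb C[a_1,\dots,a_n,b_1,\dots,b_n]$ by $\deg a_i=1$ and $\deg b_i=2$. For a polynomial $Q$ in this ring, let $\overline Q(z)$ be the result of substituting $a_i=\mu_i\cdot z$ and $b_i=z^T\Delta_iz$.

### 4.1. Admissible derivations

Let $\tau_m(A)$ be the Frobenius distance from a real matrix $A$ to the real matrices of rank at most $m$. Write $\Delta_u=\sum u_i\Delta_i$.

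**Definition 4.1.** A vector $h\in\mathbb R^n$ is *admissible* if $|h\cdot u|\leq\tau_{4n}(\Delta_u)$ for all $u\in\mathbb R^n$. The associated derivation is $\partial_h=\sum h_i\,\partial/\partial b_i$.

The admissible vectors form a symmetric convex set, and they satisfy $|h_i|\leq\|\Delta_i\|_F$.

**Lemma 4.2.** *If $h$ is admissible and $Q$ is homogeneous of degree $j$, then $\|\overline{\partial_hQ}\|\leq\frac j2\|\overline Q\|$.*

*Proof.* Fix $z$ and put $u_i=\overline{\partial Q/\partial b_i}\,(z)$. By the chain rule,
$$\nabla^2\overline Q(z)=2\Delta_u+L^T(\nabla^2Q)L,$$
where $L$ is the $2n\times d$ Jacobian of the substitution. The last term has complex rank at most $2n$, so its real and imaginary parts have rank at most $4n$. Admissibility, applied to $\operatorname{Re}u$ and $\operatorname{Im}u$, gives
$$|\overline{\partial_hQ}(z)|^2=|h\cdot u|^2\leq\tau_{4n}(\Delta_{\operatorname{Re}u})^2+\tau_{4n}(\Delta_{\operatorname{Im}u})^2\leq\tfrac14\|\nabla^2\overline Q(z)\|_F^2.$$
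Take expectations and use (1). ∎

For $\xi\in\mathbb R^d$ and $h\in\mathbb R^n$, define real parameters
$$\theta_i(\xi,h)=(\mu_i\cdot\xi,\ \xi^T\Delta_i\xi+h_i).$$

**Corollary 4.3.** *If $|\xi|\leq1$, $h$ is admissible and $Q$ is homogeneous of degree $j$, then $|Q(\theta(\xi,h))|\leq e^{j/2}\|\overline Q\|$.*

*Proof.* Taylor's formula gives $Q(\theta(\xi,h))=\sum_l\overline{\partial_h^lQ}(\xi)/l!$. Apply (1) and Lemma 4.2 to each term. ∎

### 4.2. Preserving distances

**Lemma 4.4.** *There are $\xi\in\mathbb R^d$ with $|\xi|\leq1$ and an admissible $h$ such that, for all $i,j$,*
$$|\theta_i(\xi,h)-\theta_j(\xi,h)|\gtrsim|\mu_i-\mu_j|+\|\Delta_i-\Delta_j\|_F^{1/2}.$$

*Proof.* Define a seminorm on $\mathbb R^n$ by
$$|u|_*=\inf\Big\{\sum_l\tau_{4n}(\Delta_{u^{(l)}}):u=\sum_lu^{(l)}\Big\},$$
where the sums are finite. Apply Carathéodory's theorem for cones to the points $(u^{(l)},\tau_{4n}(\Delta_{u^{(l)}}))\in\mathbb R^{n+1}$. It shows that $n+1$ summands suffice. Adding their low-rank approximations gives
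$$|u|_*\geq\tau_m(\Delta_u),\qquad m=4n(n+1).$$
Every linear functional bounded by $|\cdot|_*$ is admissible. By the Hahn–Banach theorem, for each pair $i<j$ there is an admissible $h^{ij}$ with
$$h^{ij}_i-h^{ij}_j\geq\tau_m(\Delta_i-\Delta_j).$$
Choose also unit vectors $\xi^{ij}$ and $\zeta^{ij}$ with
$$(\mu_i-\mu_j)\cdot\xi^{ij}=|\mu_i-\mu_j|,\qquad|(\zeta^{ij})^T(\Delta_i-\Delta_j)\zeta^{ij}|=\|\Delta_i-\Delta_j\|_{op}.$$

Let $\xi$ be a linear combination of all the $\xi^{ij}$ and $\zeta^{ij}$, and let $h$ be a linear combination of all the $h^{ij}$, with every coefficient in $[-n^{-2},n^{-2}]$. Then $|\xi|\leq1$ and $h$ is admissible. The two coordinates of $\theta_i-\theta_j$ are polynomials of degree at most $2$ on this cube of coefficients. Letting one coefficient at a time be nonzero, we see that their suprema are at least constant multiples of
$$|\mu_i-\mu_j|\qquad\text{and}\qquad\sqrt m\,\|\Delta_i-\Delta_j\|_{op}+\tau_m(\Delta_i-\Delta_j)\geq\|\Delta_i-\Delta_j\|_F.$$

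Discard the polynomials which vanish identically and normalize the others to have supremum $1$. Their number, their degrees and the dimension of the cube are bounded in terms of $n$. By compactness, the absolute value of their product has maximum at least $c$. At a point where it is attained, every factor has absolute value at least $c$. ∎

**Proposition 4.5.** *Let $P=\sum c_i\,\mathcal N(\mu_i,I+\Delta_i)$ with all $|\mu_i|,\|\Delta_i\|_F\leq1/2$. If $S$ is $\varepsilon$-isolated for $\rho$ and $\varepsilon\leq1$, then $\varepsilon^r|c(S)|\lesssim[P]$.*

*Proof.* Take $\xi$ and $h$ from Lemma 4.4. Let $f$ be the real Gaussian sum with coefficients $c_i$ and parameters $\theta_i(\xi,h)$. These parameters have size at most $1$, and $S$ is $c\varepsilon$-isolated for them by Lemma 2.1(a).

Let $Q_j$ be the coefficient of $t^j$ in $\sum c_i\exp(a_it+b_it^2/2)$, viewed as a polynomial in the $a_i$ and $b_i$. Then $\overline{Q_j}=F_j$ and $Q_j(\theta(\xi,h))=f_j$. Corollary 4.3 gives $[f]_R\lesssim[P]$, and Proposition 3.4 finishes the proof. ∎

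## 5. Arbitrary Gaussians

### 5.1. Two lemmas on overlapping components

In both lemmas,$$P=\sum c_i\,\mathcal N(\mu_i,I+\Delta_i).$$
For fixed $z\in\mathbb C^d$, the function $F(tz)$ is a Gaussian sum with parameters $(\mu_i\cdot z,z^T\Delta_iz)$ and Taylor coefficients $F_j(z)$. Note that $\mathbb E|\mu\cdot z|^2=|\mu|^2$ and $\mathbb E|z^T\Delta z|^2=2\|\Delta\|_F^2$.

**Lemma 5.1.** *There is $\delta_n>0$ such that, if all $|\mu_i|,\|\Delta_i\|_F\leq\delta_n$, then $\|dP/d\gamma_0\|_{L^2(\gamma_0)}\lesssim[P]$.*

*Proof.* Put $s(z)^2=1+\sum_i(|\mu_i\cdot z|^2+|z^T\Delta_iz|)$. By Lemma 3.1(b),
$$|F(z)|\leq Ce^{Cs(z)^2}\max_{j\leq R}|F_j(z)|.$$
Lemma 2.2 gives $\|s^2-1\|_{L^q}\lesssim q\delta_n$ for all $q\geq2$. Hence $\mathbb Ee^{4Cs^2}\lesssim1$ when $\delta_n$ is small. The Cauchy–Schwarz inequality and Lemma 2.2 now give $\|F\|\lesssim[P]$. ∎

**Lemma 5.2.** *Suppose that all $|\mu_i|,\|\Delta_i\|_F\leq M$ and that $J$ is $\delta$-isolated for the distance $|\mu-\mu'|+\|\Delta-\Delta'\|_F$. Then $[P^J]\leq C_{M,\delta}[P]$.*

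*Proof.* By Markov's inequality and Lemma 2.2, there are $M',\delta'>0$, depending only on $n,M,\delta$, such that with probability at least $3/4$ the parameters of $F(tz)$ have size at most $M'$ and $J$ is $\delta'$-isolated for them. With probability at least $3/4$ we also have $\max_{j\leq R}|F_j(z)|\leq2[P]$.

On the intersection of these events, Lemma 3.2 gives $|F_j^J(z)|\leq C_{M,\delta}[P]$ for $j\leq R$. The intersection has probability at least $1/2$, so Lemma 2.2 applies. ∎

### 5.2. Test sets

**Definition 5.3.** Let $\mathcal A$ consist of the Boolean combinations of at most $n^2+3$ subsets of $\mathbb R^d$ of the following two types:

* $\{q>0\}$, where $q$ is a polynomial of degree at most $2$;
* $\{\psi_P>t\}$, for a signed mixture $P$, an arbitrary base Gaussian, and $t\in\mathbb R$.

Put $\|P\|_{\mathcal A}=\sup_{A\in\mathcal A}|P(A)|$.

**Lemma 5.4.** *The VC dimension of $\mathcal A$ is at most $Cd^2$.*

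*Proof.* Let $P=\sum c_i\,\mathcal N(\mu_i,\Sigma_i)$, take the base $\mathcal N(\mu_0,\Sigma_0)$, and put $B=\Sigma_0^{-1}$. Let $U(\xi)$ be the Taylor polynomial of degree $R$ of
$$\sum_ic_i\exp\big((\mu_i-\mu_0)\cdot\xi+\tfrac12\xi^T(\Sigma_i-\Sigma_0)\xi\big).$$
The Gaussian integral formula for Hermite polynomials gives
$$\psi_P(x)=\mathbb E\,U(B(x-\mu_0)+iY),\qquad Y\sim\mathcal N(0,B).$$
By Wick's formula, this is a polynomial of bounded degree in $x$ and the entries of the $c_i,\mu_i,\Sigma_i$ and $B$.

Thus $\mathcal A$ is contained in a bounded number of families, each defined by boundedly many polynomial inequalities of bounded degree with $O(d^2)$ real parameters. Such a family has VC dimension $O(d^2)$ by the theorem of Goldberg and Jerrum [GJ95]. ∎

### 5.3. The main inequality

**Theorem 5.5.** *Let $P=\sum_{i=1}^nc_i\gamma_i$ be any signed mixture. If $S$ is $\varepsilon$-isolated for $\rho$ and $\varepsilon\leq1$, then*
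$$\varepsilon^{2n-2}|c(S)|\lesssim\|P\|_{\mathcal A}.$$

*Proof.* Suppose that $\|P\|_{\mathcal A}/(\varepsilon^r|c(S)|)\to0$ along a sequence, in which the dimension may vary. We may assume that $S$ is fixed and that every $d_{TV}(\gamma_i,\gamma_j)$ converges. In this proof, constants may depend on these limits.

Say that $i$ and $j$ lie in the same *cluster* if the limit is $0$, and in the same *family* if it is less than $1$. Both are equivalence relations. For transitivity of the second, make the middle Gaussian standard and apply Lemma 2.1.

Choose a member $\gamma_J$ of each cluster $J$, and compute $[P^J]$ with base $\gamma_J$. By Lemma 2.1, the parameters of $J$ in these coordinates tend to zero. Proposition 4.5, applied to each $S\cap J$, gives
$$\varepsilon^r|c(S)|\lesssim\max_J[P^J].$$
Rescale $P$ so that this maximum is $1$, and assume that it is attained at a fixed cluster $J_0$. Then $\|P\|_{\mathcal A}\to0$, and Lemma 5.1 gives
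$$\|dP^J/d\gamma_J\|_{L^2(\gamma_J)}\leq C\qquad\text{for every cluster }J. \tag{4}$$

Let $\Gamma$ be the family containing $J_0$, and take $\gamma_{J_0}$ as base. By Lemma 2.1, the parameters of $\Gamma$ are bounded and $J_0$ stays isolated in $\Gamma$. Lemma 5.2 shows that $[P^\Gamma]\geq\kappa$ for a fixed $\kappa>0$. By (2), the polynomial $\psi=\psi_{P^\Gamma}/[P^\Gamma]$ satisfies
$$\int\psi^2\,d\gamma_{J_0}=1,\qquad\int\psi\,dP^\Gamma\geq\kappa.$$
If $J\subset\Gamma$, then $d_{TV}(\gamma_J,\gamma_{J_0})$ stays away from $1$. By Chebyshev's inequality under $\gamma_{J_0}$, a set $\{|\psi|\leq C\}$ therefore has $\gamma_J$-measure bounded below. Lemma 2.2 gives $\|\psi\|_{L^4(\gamma_J)}\leq C$.

Let $p_i$ be the density of $\gamma_i$ and define
$$E=\bigcup_{i\in\Gamma}\bigcap_{j\notin\Gamma}\{p_i>p_j\},\qquad E_T=E\cap\{|\psi|\leq T\}.$$
Then $\gamma_i(E)\to1$ for $i\in\Gamma$ and $\gamma_j(E)\to0$ for $j\notin\Gamma$. For $J\subset\Gamma$, Hölder's inequality and (4) give
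$$\Big|\int_{E_T^c}\psi\,dP^J\Big|\leq C\gamma_J(E_T^c)^{1/4}\leq C/T+o(1).$$
For the remaining clusters,
$$\Big|\int_{E_T}\psi\,dP^J\Big|\leq CT\gamma_J(E)^{1/2}=o(1).$$
Fix $T$ large. Late in the sequence we obtain
$$\frac\kappa2\leq\int_{E_T}\psi\,dP=\int_0^T\big(P(E_T\cap\{\psi>t\})-P(E_T\cap\{\psi<-t\})\big)\,dt\leq2T\|P\|_{\mathcal A}.$$
This contradicts $\|P\|_{\mathcal A}\to0$. ∎

**Corollary 5.6.** *Let $n=2k$. Any $G,G'\in\mathcal G_{k,d}$ have a coupling $\pi$ such that*
$$\int\rho^{\,4k-2}\,d\pi\lesssim\|P_G-P_{G'}\|_{\mathcal A}.$$

*Proof.* Take a minimum spanning tree, for the metric $\rho$, on the union of the supports. An edge $e$ of length $\ell_e\leq2$ cuts off a set $S_e$, which is $\ell_e$-isolated by minimality. Transport along the tree gives a coupling in which mass exactly $|(G-G')(S_e)|$ crosses each edge $e$. Since a path has fewer than $n$ edges,
$$\int\rho^r\,d\pi\leq n^{r-1}\sum_e\ell_e^r\,|(G-G')(S_e)|.$$
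Apply Theorem 5.5 to each term with $\varepsilon=\ell_e/2$. ∎

The inequality in Theorem 1.1 follows, because $d_{TV}\leq\rho$ and $\|P_G-P_{G'}\|_{\mathcal A}\leq d_{TV}(P_G,P_{G'})$.

**Remark 5.7.** The same coupling satisfies $\int d_{TV}(\gamma^\circ,\gamma'^\circ)^{2k-1}d\pi\lesssim d_{TV}(P_G,P_{G'})$. Thus the covariances are determined with the better exponent $1/(2k-1)$.

*Proof of the upper bound in Theorem 1.3.* Let $P_N$ and $\widetilde P_N$ be the empirical measures before and after corruption. Choose $\widehat G$, from a fixed countable dense subset of $\mathcal G_{k,d}$, to minimize $\|P_{\widehat G}-\widetilde P_N\|_{\mathcal A}$ within $1/N$. Then
$$\|P_{\widehat G}-P_G\|_{\mathcal A}\leq2\|P_N-P_G\|_{\mathcal A}+2\eta+1/N.$$
For a class of VC dimension $V$, the expected uniform deviation of the empirical measure is $O(\sqrt{V/N})$ [DL01]. Lemma 5.4, Corollary 5.6 and Jensen's inequality give the result. ∎

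## 6. Optimality

### 6.1. Matching moments

Mixtures of centered Gaussians match many moments, but they do not show that Theorem 1.1 is sharp, because of Remark 5.7. We need examples whose means differ.

**Proposition 6.1.** *For every $k\geq2$ there is a real Gaussian sum $f$ with $k$ positive and $k$ negative coefficients such that $f(t)=O(t^{4k-2})$ and $\sum c_i\delta_{a_i}\neq0$.*

*Proof.* For $k=2$ we use the parametrization of [HP15]. Given $\alpha>0$ and $\beta\in\mathbb R$, let $Z$ be the centered two-valued random variable with $Z^2=\beta Z+\alpha$. Its cumulants of orders $2$ to $5$ are
$$\alpha,\qquad\alpha\beta,\qquad\alpha\beta^2-2\alpha^2,\qquad\alpha\beta^3-8\alpha^2\beta.$$
Consider the two-term sum with positive coefficients
$$g(t)=e^{x_0+x_1t+x_2t^2/2}\;\mathbb E\,e^{Z(t+\lambda t^2/2)}.$$
Let $\kappa_j$ be the derivatives of $\log g$ at zero. The numbers $\kappa_0,\kappa_1,\kappa_2$ can be prescribed using $x_0,x_1,x_2$. With $\sigma=\beta+3\lambda$, expansion gives
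$$\begin{aligned}\kappa_3&=\alpha\sigma,\\ \kappa_4&=\alpha(\sigma^2-6\lambda^2)-2\alpha^2,\\ \kappa_5&=\alpha(\sigma^3+\sigma^2\lambda-18\sigma\lambda^2+18\lambda^3)-\alpha^2(8\sigma-4\lambda).\end{aligned}$$

The equations $\kappa_3=1$ and $\kappa_4=0$ have two branches, given by $\sigma=1/\alpha$ and $\alpha\lambda=\pm\sqrt{(1-2\alpha^3)/6}$. Along them $\alpha^2\kappa_5$ is analytic at $\alpha=0$, with the distinct negative values $-2\pm4/\sqrt6$. A sufficiently negative value of $\kappa_5$ is therefore attained on both branches, at different values of $\alpha$ and with $d\kappa_5/d\alpha\neq0$.

This gives sums $g_+$ and $g_-$ which agree through degree $5$. Their distributions of the parameter $a$ differ, since $\alpha$ is the variance of that distribution. We also have $\partial(\kappa_3,\kappa_4)/\partial(\sigma,\lambda)=-12\alpha^2\lambda\neq0$, so $\kappa_0,\dots,\kappa_5$ are local coordinates near $g_+$. Perturbing $g_+$ yields a smooth family $\phi_y$ of four-term sums, with $\phi_0=g_+-g_-$, whose first six Taylor coefficients are $y_0,\dots,y_5$. By Lemmas 3.1 and 3.3 with $n=4$, after rescaling $t$, the coefficient $\kappa$ of $t^6$ in $\phi_0$ is nonzero. The sum $\phi_0$ settles the case $k=2$.

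For $k>2$, put $L=2k-4$ and consider
$$f(t)=s^{-6}\phi_y(st)+\sum_{l=1}^Lc_l\exp(a_lt+lt^2),\qquad y_j=s^{6-j}w_j .$$
Its coefficients extend smoothly to $s=0$, where the first summand becomes $\sum_{j\leq5}w_jt^j+\kappa t^6$. We solve $f_0=\dots=f_{2L+5}=0$ for the unknowns $w_j,c_l,a_l$.

At $s=0$, take all $a_l=0$ and use the $w_j$ to solve the first six equations. The remaining odd equations hold automatically. The remaining even ones read
$$\sum_lc_l\,l^i=-6\kappa\,\delta_{i,3}\qquad(3\leq i\leq L+2),$$
and Lagrange interpolation gives $c_l=6\kappa(-1)^l\binom Ll l^{-3}$. Half of these numbers are positive and half are negative.

The Jacobian is block triangular. Its diagonal blocks are the identity, $(l^i/i!)$ and $(c_ll^i/i!)$, all of which are invertible. The implicit function theorem gives a solution with the same signs for small $s>0$, and $2L+5=4k-3$. Finally, the first four terms contribute total variation of order $s^{-6}$ to $\sum c_i\delta_{a_i}$, while the other terms stay bounded. This measure is therefore nonzero. ∎

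### 6.2. The lower bounds

Take $f$ from Proposition 6.1. After multiplying by a constant and by $\exp(-a_1t-b_1t^2/2)$, we may assume that $c_1>0$, that $\theta_1=0$, and that the positive coefficients sum to $1$. Since $f(0)=0$, the negative ones sum to $-1$. For small $\varepsilon>0$, let $G_\varepsilon$ and $G'_\varepsilon$ be given by the positive and negative terms, with weights $|c_i|$ and components
$$\mathcal N(\varepsilon a_i,1+\varepsilon^2b_i)\otimes\mathcal N(0,I_{d-1}).$$
Testing on the half-space $\{x_1>0\}$ shows that components $i$ and $j$ are at distance at least $c\varepsilon|a_i-a_j|-C\varepsilon^3$. Since $\sum c_i\delta_{a_i}\neq0$,
$$W_1(G_\varepsilon,G'_\varepsilon)\gtrsim\varepsilon. \tag{5}$$

The difference $P$ of the two mixtures has $F(z)=f(\varepsilon z_1)$, so Lemma 5.1 gives $\|dP/d\gamma_0\|_{L^2}\lesssim\varepsilon^{4k-2}$. Moreover $P_{G_\varepsilon}\geq c_1\gamma_0$. Hence the total variation and Hellinger distances between the two mixtures are both $O(\varepsilon^{4k-2})$. Together with (5), this completes the proof of Theorem 1.1. ∎

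*Proof of the lower bound in Theorem 1.3.* Choose $\varepsilon^{4k-2}=c\max(\eta,N^{-1/2})$ with $c$ small.

If $\eta\leq N^{-1/2}$, the Hellinger bound shows that the two laws of the uncorrupted sample are at total variation distance at most $1/2$.

If $\eta>N^{-1/2}$, couple the observations so that each pair disagrees with probability at most $\eta/2$. With probability at least $1/2$ there are at most $\eta N$ disagreements, and the adversary can turn one sample into the other.

In either case, the observed data under $G_\varepsilon$ and $G'_\varepsilon$ can be made to coincide with probability at least $1/2$. The triangle inequality and (5) give $\mathcal R\gtrsim\varepsilon$. ∎

## 7. Future Directions

### 7.1. Joint dependence on dimension and sample size

When $\eta=0$ and $d$ grows with $N$, the two bounds in Theorem 1.3 do not match. A covariance perturbation of high rank resembles a shift of the mean in dimension $d^2$. In view of [DWYZ23], this suggests the following statement, which we have not proved.

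**Conjecture 7.1.** *For $k\geq2$, $\eta=0$ and $N\geq d^2$, the risk $\mathcal R$ has order $(d^2/N)^{1/4}+N^{-1/(8k-4)}$.*

### 7.2. Constants and algorithms

Our compactness arguments give no explicit bound on $C_k$. We also do not know whether the optimal error $\eta^{1/(4k-2)}$ can be attained in time polynomial in $d$ for fixed $k$.
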